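\documentclass[a4paper,12pt]{article}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\title{A Subexponential Algorithm for Finding the Sink of Unique Sink Orientations on Cubes and Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  In a \emph{unique sink orientation} (USO) of the $n$-dimensional cube, every face has exactly one sink. We study how many oracle queries are needed to find the sink of the whole cube. Subexponential algorithms have been known only for acyclic orientations. For general USOs the best bound has been $O(1.438^n)$ since 2001. We give a randomized algorithm that finds the sink of \emph{every} USO of the $n$-cube in expected time $2^{O(n^{0.97})}$. On a $d$-dimensional grid whose side lengths sum to $N$, it yields algorithms with $2^{O(d^{0.97})}\log N$ vertex queries and with $O(dN)+2^{O(d^{0.97})}$ edge queries. It also yields the first subexponential algorithm for the P-matrix linear complementarity problem.
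\end{abstract}

\section{Introduction}
A $d$-dimensional \emph{grid} has vertex set $[n_1]\times\cdots\times[n_d]$, and its edges join the vertices that differ in a single position. Replacing each factor by a nonempty subset gives a \emph{subgrid}. When all factors have size two, the grid is a \emph{cube} and its subgrids are the \emph{faces}. An orientation of the edges is a \emph{unique sink orientation} (USO) if every subgrid contains exactly one vertex with no outgoing edge inside that subgrid.

The task is to find the sink of the whole grid when the orientation is available only through an oracle. A \emph{vertex query} returns the directions of all edges at one vertex, and an \emph{edge query} returns the direction of one edge.

Much of the interest in this task comes from the problems that reduce to it. Stickney and Watson \cite{stickney} showed that a \emph{linear complementarity problem} with a P-matrix (PLCP) defines a cube USO whose sink gives the solution. The generalized version of the problem (PGLCP) defines a grid USO in the same way \cite{grids}, and every linear program defines a cube USO \cite{lpuso}. In each case a query is answered by linear algebra, so the number of arithmetic operations does not depend on the size of the input numbers.

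From dimension three on, a USO may contain directed cycles, even when it comes from a PLCP. The known subexponential algorithms measure their progress along a topological order of the vertices, and their analysis fails in the presence of cycles. Whether general USOs admit any subexponential algorithm has been open since Szab\'o and Welzl \cite{szabo} began the systematic study of the problem. We show that they do.

\subparagraph{Previous work.} For the $n$-cube, Szab\'o and Welzl \cite{szabo} gave a deterministic algorithm with $O(1.61^n)$ vertex queries and a randomized one with $O(1.47^n)$. A computation of Rote for $n=3$ lowers the latter bound to $O(1.438^n)$. These bounds have not been improved since; see \cite{hansen} for a recent account. Schurr and Szab\'o \cite{schurr} proved that deterministic algorithms need $\Omega(n^2/\log n)$ queries. For the PLCP, Fearnley et al.~\cite{ueopl} obtained a faster randomized algorithm, which is still exponential in $n$.

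For \emph{acyclic} cube USOs, G\"artner \cite{facet} adapted the algorithms of Kalai \cite{kalai} and of Matou\v{s}ek, Sharir and Welzl \cite{msw} to use $e^{2\sqrt n}$ queries in expectation. Hansen and Zwick \cite{hansen} reduced this to $e^{\sqrt{(2+o(1))n}}$, and Zwick \cite{zwick} treated acyclic grids.

For general grids, write $N=n_1+\cdots+n_d$. The randomized algorithms of G\"artner et al.~\cite{grids,violator} use $O(N)$ edge queries for fixed $d$, with an exponential dependence on $d$. Barba et al.~\cite{barba} studied deterministic algorithms in the plane. Sun, Zhang and Zhang \cite{sun} showed that the deterministic vertex query complexity of the planar case is exactly $N-1$, and deduced an $O(N^{\lceil d/2\rceil})$ bound in dimension $d$. Their proof rests on a combinatorial lemma about what a few queried vertices reveal about the others. They asked whether higher dimensions have a property of this kind.

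\subparagraph{Our contributions.} Our main result, Theorem \ref{thm-cube}, is a Las Vegas algorithm that finds the sink of any USO of the $n$-cube in expected time
\[
  2^{O(n^{31/32}\log n)}\leq 2^{O(n^{0.97})}.
\]
The bound counts all computation as well as the queries. Hence the PLCP can be solved with $2^{O(n^{0.97})}$ arithmetic operations in expectation (Corollary \ref{cor-lcp}). For grids we obtain $2^{O(d^{0.97})}\log N$ vertex queries (Theorem \ref{thm-vertex}) and $O(dN)+2^{O(d^{0.97})}$ edge queries (Theorem \ref{thm-edge}). The exponent has not been optimized, and the hidden constants are very large.

The algorithm works with the faces obtained by fixing a set $X$ of coordinates to zero. It solves a few faces with large $X$ recursively, and then descends to $X=\emptyset$. The descent is affordable for two reasons.

First, the sinks of these faces can be partly \emph{predicted} from each other. In any dense family of faces that add two coordinates to a common set $X$, one of four explicit rules predicts many coordinates of the sinks with few errors (Lemmas \ref{lem-rule} and \ref{lem-derive}). Once these coordinates are fixed, a recursive call of much smaller dimension finds the rest.

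Second, although each step of the descent needs several sample coordinates, all steps can draw their samples from \emph{one} random set $U$ (Lemma \ref{lem-pool}). This set is only slightly larger than the sets $X$ at which the descent starts. So the exponentially many branches of the computation share a small number of starting faces. The proof uses the container method, which originates with Kleitman and Winston \cite{kw} and was developed for hypergraphs in \cite{bms,st}. We prove the simple version that we need.

The passage from cubes to grids combines two known tools: the induced orientation of Barba et al.~\cite{barba}, and the sampling schemes of Clarkson \cite{clarkson}, which were applied to grid USOs in \cite{violator}.

\subparagraph{Paper organization.} Section 2 fixes the notation and collects basic facts. Section 3 treats the vertex query model, first on cubes and then on grids. Section 4 uses these algorithms as a black box for the edge query model. Section 5 lists open problems.

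\section{Preliminaries}

Let $[n]=\{1,\ldots,n\}$. The $n$-cube has vertex set $\{0,1\}^n$, and the elements of $[n]$ are its \emph{coordinates}. We write $X+a$ for $X\cup\{a\}$ and $X\triangle Y$ for the symmetric difference. A \emph{list} is a finite sequence, possibly with repeated entries. To \emph{solve} a face or a subgrid means to find its sink.

Fix a USO of the $n$-cube. For a vertex $x$, let $\hat x$ be the vertex obtained from $x$ by flipping all coordinates in which $x$ has an outgoing edge. One vertex query reveals $\hat x$. Our algorithm for cubes rests on the following standard property.

\begin{lemma}[\cite{szabo}]\label{lem-sw}
  For any two distinct vertices $x,y$ of a cube USO there is a coordinate $i$ with $x_i\neq y_i$ in which exactly one of $x,y$ has an outgoing edge. Equivalently, $x_i\neq y_i$ and $\hat x_i=\hat y_i$.
\end{lemma}

For $X\subseteq[n]$, let $z^X$ be the sink of the face $\{x\mid x_i=0\text{ for all }i\in X\}$. The \emph{label} of $X$ is the vector $\varphi(X)=\widehat{z^X}\in\{0,1\}^n$. Thus $z^X_j=\varphi_j(X)$ for every $j\notin X$, and $\varphi(\emptyset)$ is the global sink.

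\begin{lemma}\label{lem-label}
  For any two distinct sets $X,Y\subseteq[n]$ there is an $i\in X\triangle Y$ with $\varphi_i(X)=\varphi_i(Y)$. In particular, $\varphi_j(X)=\varphi_j(X+j)$ for all $j\notin X$.
\end{lemma}

\begin{proof}
  If $z^X=z^Y$, the labels are equal. Otherwise Lemma \ref{lem-sw} gives an $i$ with $z^X_i\neq z^Y_i$ and $\varphi_i(X)=\varphi_i(Y)$. On $X\cap Y$ both sinks are zero, and outside $X\cup Y$ both agree with their labels. So $i\in X\triangle Y$.
\end{proof}

\subparagraph{Induced cube USO.} For grids we use a $d$-dimensional form of a construction of Barba et al.~\cite{barba}. Let $G$ be a $d$-dimensional grid USO whose factors have size at least two, and split every factor into two nonempty parts. Each $y\in\{0,1\}^d$ selects one part of each factor, and hence a subgrid $G_y$. For adjacent $y,y'\in\{0,1\}^d$, let $y$ point to $y'$ if the sink of $G_y$ has an outgoing edge into $G_{y'}$.

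\begin{lemma}\label{lem-induced}
  This defines a USO of the $d$-cube. If $y$ is its sink, then the sink of $G_y$ is the sink of $G$.
\end{lemma}

\begin{proof}
  For a face $F$ of the $d$-cube, the subgrids $G_y$ with $y\in F$ partition a subgrid $G_F$. A vertex $y\in F$ points to no vertex of $F$ if and only if the sink of $G_y$ is the sink of $G_F$. This holds for exactly one $y\in F$. Applied to the faces of dimension one, this also shows that every edge gets exactly one direction.
\end{proof}

\section{Vertex Query Model}

We first show how a prediction of a label is turned into the label, and then how predictions are obtained. Next we show that one random set supplies all the samples that are needed. This gives the algorithm for cubes, which we extend to grids at the end of the section.

Fix a USO of the $n$-cube, where $n$ is at least a sufficiently large absolute constant $n_0$. The main parameters are
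\[
  L=\lfloor n^{1/32}\rfloor,\qquad h=\lceil L^{20.5}\rceil,\qquad R=(L+1)h,\qquad K=LR.
\]
Our aim is to find the sink by solving $n^{O(R/L)}$ faces of dimension $n-R$ and $n^{O(K/L)}$ faces of dimension at most $n-K$. In both cases the number of calls is only $n^{O(1/L)}$ per eliminated dimension. We also use the auxiliary parameters
\[
  \gamma=\frac{1}{1024L^3},\quad
  \eta=\frac{1}{16L^2},\quad
  \tau=\frac{\gamma}{50L},\quad
  q=\Big\lceil\frac{9\ln(16n^2)}{\tau}\Big\rceil,\quad
  M=\Big\lceil\frac{16K}{\gamma^2\eta}\Big\rceil,
\]
\[
  B=\Big\lceil\frac{8q}{\eta}\Big\rceil,\qquad
  t=\Big\lceil\frac{16}{\gamma}\ln\frac1\eta\Big\rceil,\qquad
  s=tB,\qquad w=Ls.
\]
They satisfy
\begin{equation}\label{eq-sizes}
\begin{gathered}
  q=O(L^4\log n),\qquad w=O(L^{10}\log^2n),\\
  R=\Theta(L^{21.5}),\qquad K=\Theta(L^{22.5}),\qquad M=\Theta(L^{30.5}).
\end{gathered}
\end{equation}

\subparagraph{Hints.} A \emph{hint} for a set $X$ consists of a set $J\subseteq[n]\setminus X$ and a bit $v_j$ for each $j\in J$. It is \emph{accurate} if $|J|\geq K$ and $v_j\neq\varphi_j(X)$ for at most $|J|/L$ coordinates $j\in J$.

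\begin{lemma}\label{lem-hint}
  Given a hint for $X$, we can decide whether it is accurate, and if so compute $\varphi(X)$, by solving $n^{O(R)}$ faces of dimension at most $n-K$ and spending $n^{O(R)}$ further time.
\end{lemma}

\begin{proof}
  If $|J|<K$ the hint is not accurate. Otherwise split $J$ into blocks of size between $K$ and $2K$. For every block, and every way of changing at most $2R$ of its hinted bits, solve the face in which $X$ is fixed to zero and the block is fixed to the resulting bits. One more query tells whether the sink of this face is $z^X$.

  If the hint is accurate, some block contains at most $2K/L=2R$ wrong bits. Then one of our faces contains $z^X$, which must be its sink. So if $z^X$ is not found, the hint is not accurate. If it is found, we know $\varphi(X)$ and can check the hint directly.
\end{proof}

By Lemma \ref{lem-label}, the labels of $K$ different sets $X+j$ with $j\notin X$ give an accurate hint for $X$, with no wrong bit at all. Used alone, this would replace one label by $K$ labels at every level. We therefore need a second source of hints.

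\subparagraph{Prediction rules.} Fix a set $A\subseteq[n]$. A \emph{pair} will mean an ordered pair of distinct coordinates outside $A$. We want to use the label of $A+c+u$ to predict the $c$-th bit of the label of $A+a+b$. For two pairs $(a,b)$ and $(c,u)$, put
\[
  S_0=\emptyset,\qquad S_1=\{u\},\qquad S_2=\{a,b\},\qquad S_3=\{a,b,u\}.
\]
For $k\in\{0,1,2,3\}$, the \emph{rule} $(k,c,u)$ \emph{fires} at $(a,b)$ if $a,b,c,u$ are distinct and the labels $\varphi(A+a+b)$ and $\varphi(A+c+u)$ differ in every coordinate of $S_k$. A rule that fires predicts that the two labels agree in coordinate $c$. It \emph{errs} at $(a,b)$ if it fires and this prediction is false.

By Lemma \ref{lem-label}, a rule with $k=3$ never errs, but it may never fire either. The next lemma is the combinatorial core of the paper. It says that for some $k$ the rules fire reasonably often and err much more rarely. A set $H$ of pairs is \emph{symmetric} if $(a,b)\in H$ implies $(b,a)\in H$. Given $H$, we write $f$ and $g$ for the probabilities that a rule fires and errs, respectively, at a uniformly random pair of $H$.

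\begin{lemma}\label{lem-rule}
  Let $V\subseteq[n]$ with $|V|\geq M$, and let $H\subseteq V^2$ be a symmetric set of at least $\eta|V|^2$ pairs. There is a $k\in\{0,1,2,3\}$ such that, for at least $\gamma|H|$ pairs $(c,u)\in H$, the rule $(k,c,u)$ satisfies $f-4Lg\geq\gamma$.
\end{lemma}

\begin{proof}
  Draw $(a,b)$ and $(c,u)$ independently and uniformly from $H$. Let $\pi_k$ be the probability that $(k,c,u)$ fires at $(a,b)$, and put $\pi_4=0$. At most $4|V|$ pairs of $H$ meet a given pair, so $\pi_0\geq1-4/(\eta M)\geq1/2$.

  We claim that $(k,c,u)$ errs at $(a,b)$ with probability exactly $\pi_{k+1}$. It errs when the four coordinates are distinct and the two labels differ on all of $S_k+c$. For $k=0,1,2$ this set is $\{c\}$, $\{c,u\}$ and $\{a,b,c\}$, respectively. The distribution is invariant under exchanging $c$ with $u$, which turns the first set into $S_1$ and the third into $S_3$. It is also invariant under exchanging the two pairs, which turns the second set into $S_2$. For $k=3$ the labels would differ on all of $\{a,b,c,u\}$, contrary to Lemma \ref{lem-label}. This proves the claim.

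  Now the sum
  \[
    \sum_{k=0}^3(4L)^k(\pi_k-4L\pi_{k+1})
  \]
  telescopes to $\pi_0\geq1/2$. One of its terms is at least $1/8$, and for that $k$ we have $\pi_k-4L\pi_{k+1}\geq1/(8(4L)^3)=2\gamma$. By the claim, the left side is the average of $f-4Lg$ over $(c,u)\in H$. Since $f-4Lg\leq1$, at least a $\gamma$ fraction of these values are at least $\gamma$.
\end{proof}

\subparagraph{One step of the descent.} The algorithm does not know which rules are reliable, so it tests them on labels that it already has. We define a procedure \textsc{Step}. Its input consists of
\begin{itemize}
  \item a set $A$ and a list $D$ of coordinates, whose entries in $A$ are ignored;
  \item for every other entry $u$ of $D$, a set $\Gamma_u\subseteq[n]\setminus(A+u)$ together with the labels $\varphi(A+c+u)$ for all $c\in\Gamma_u$.
\end{itemize}
We call these pairs $(c,u)$ the \emph{given} pairs. A \emph{test} is a list $Q$ of $q$ given pairs. For a rule, let $\bar f$ and $\bar g$ be the fractions of the entries of $Q$ at which it fires and errs. The rule \emph{passes} $Q$ if $\bar f-2L\bar g\geq\gamma/2$. For a rule $(k,c,u)$ with $(c,u)$ given, this can be decided from the input.

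Let $(a,b)$ be any pair. Every entry $u\notin A$ of $D$, every $k$ and every test $Q$ define the following hint for $A+a+b$:
\begin{equation}\label{eq-hint}
\begin{gathered}
  J=\{c\in\Gamma_u\mid (k,c,u)\text{ passes }Q\text{ and fires at }(a,b)\},\\
  v_c=\varphi_c(A+c+u).
\end{gathered}
\end{equation}
This hint depends on the unknown label $\varphi(A+a+b)$ only through its bits in the coordinates $a,b,u$. We substitute all possible values for these three bits, and call the resulting hints the \emph{candidates} for $(a,b)$. The pair is \emph{derived} if one of its candidates is accurate. Note that $(a,b)$ is derived if and only if $(b,a)$ is.

\textsc{Step} applies Lemma \ref{lem-hint} to all candidates for all pairs, and so finds the derived pairs and their labels. It returns the set
\[
  \{a\notin A\mid (a,b)\text{ is derived for at least }K\text{ coordinates }b\}
\]
together with $\varphi(A+a)$ for each of its members $a$. These labels are computed by Lemma \ref{lem-hint} from the bits $\varphi_b(A+a)=\varphi_b(A+a+b)$. There are $n^{O(q)}$ candidates and $q\leq R$. Hence \textsc{Step} solves $n^{O(R)}$ faces of dimension at most $n-K$ and spends $n^{O(R)}$ further time. Its output is determined by its input and the USO.

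If $D$ is random, then \textsc{Step} derives almost all pairs that could have been given in both orders, although it sees only a few of them.

\begin{lemma}\label{lem-derive}
  Let $A,V\subseteq[n]$ with $|V|\geq M$. Fix a set $\Gamma_u\subseteq[n]\setminus(A+u)$ for every $u\in V\setminus A$, and let
  \[
    P=\{(a,b)\in(V\setminus A)^2\mid a\in\Gamma_b\text{ and }b\in\Gamma_a\}.
  \]
  Run \textsc{Step} with a uniformly random list $D\in V^s$ and the sets $\Gamma_u$ of its entries. Then the expected number of pairs of $P$ that are not derived is at most $2\eta|V|^2$.
\end{lemma}

\begin{proof}
  Reveal $D$ in $t$ batches of $B$ entries. A pair derived from a prefix of $D$ is also derived from every longer prefix, because all its candidates remain candidates. Suppose that some batches have been revealed, and let $H$ be the symmetric set of pairs of $P$ not derived from them. We show that if $|H|\geq\eta|V|^2$, then with probability at least $1/2$ a $\gamma/8$ fraction of $H$ is derived after the next batch.

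  Take $k$ from Lemma \ref{lem-rule}. Call a pair $(c,u)\in H$ \emph{strong} if the rule $(k,c,u)$ satisfies $f-4Lg\geq\gamma$. Call $u$ \emph{rich} if $(c,u)$ is strong for at least $\gamma\eta|V|/2$ coordinates $c$. There are at least $\gamma\eta|V|^2$ strong pairs, and so at least $\gamma\eta|V|/2$ rich coordinates. The batch $u_1,\ldots,u_B$ misses all of them with probability at most $\exp(-B\gamma\eta/2)\leq1/8$.

  Next we find a good test. For the analysis only, draw $c_1,\ldots,c_B$ independently and uniformly from $V$. The number of indices $i$ with $(c_i,u_i)\in H$ is binomial with mean at least $8q$. By Chebyshev's inequality it is less than $q$ with probability at most $1/8$. Otherwise let $Q$ consist of the first $q$ such pairs. They are given pairs, since $H\subseteq P$, and they are independent and uniform in $H$.

  By Bernstein's inequality, an event of probability $p$ has a frequency in $Q$ that differs from $p$ by more than $\delta=p/4+\tau$ with probability at most
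  \[
    2\exp\Big(-\frac{q\delta^2}{2p+2\delta/3}\Big)\leq2\exp(-q\tau/9)\leq\frac1{8n^2}.
  \]
  So, except with probability $1/4$, all of the at most $n^2$ rules with our value of $k$ satisfy
  \begin{equation}\label{eq-faithful}
    |\bar f-f|\leq f/4+\tau\qquad\text{and}\qquad|\bar g-g|\leq g/4+\tau.
  \end{equation}

  Thus with probability at least $1/2$ the batch contains a rich coordinate $u$ and there is a test $Q$ satisfying \eqref{eq-faithful}. Assume this. Since $(2L+1)\tau\leq0.06\gamma$, the inequalities \eqref{eq-faithful} give
  \[
    \tfrac34(f-4Lg)-0.06\gamma\;\leq\;\bar f-2L\bar g\;\leq\;\tfrac54(f-Lg)+0.06\gamma.
  \]
  Let $C$ be the set of $c\in\Gamma_u$ for which $(k,c,u)$ passes $Q$. By the left inequality, $C$ contains every $c$ for which $(c,u)$ is strong. Hence $|C|\geq\gamma\eta M/2$. By the right inequality, $f-Lg\geq\gamma/4$ for every $c\in C$.

  Define the \emph{score} of a pair $(a,b)\in H$ as the number of rules $(k,c,u)$ with $c\in C$ that fire at it, minus $L$ times the number that err at it. The score is at most $|C|$, and its average over $H$ is at least $\gamma|C|/4$. So at least a $\gamma/8$ fraction of $H$ has score at least
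  \[
    \gamma|C|/8\geq\gamma^2\eta M/16\geq K.
  \]
  For such a pair, the hint \eqref{eq-hint} has $|J|\geq K$ and at most $|J|/L$ wrong bits. The pair is therefore derived, as claimed.

  Finally, let $H_i$ be the set $H$ after $i$ batches. Put $\xi_i=|H_i|/|V|^2$ if this ratio is at least $\eta$, and $\xi_i=0$ otherwise. We have shown that $\E\xi_{i+1}\leq(1-\gamma/16)\E\xi_i$. Hence $\E\xi_t\leq\eta$, and $\E|H_t|\leq2\eta|V|^2$.
\end{proof}

\subparagraph{Resolving lists.} We now iterate \textsc{Step}. For a set $A$ and lists $D_1,\ldots,D_\ell$, define a set $\Gamma(A;D_1,\ldots,D_\ell)$ as follows. For $\ell=0$ it is $[n]\setminus A$. For $\ell\geq1$ it is the output of \textsc{Step} on the set $A$, the list $D_1$ and the sets
\[
  \Gamma_u=\Gamma(A+u;D_2,\ldots,D_\ell).
\]
We view a list $W$ of $w$ coordinates outside $X$ as a sequence $D_1,\ldots,D_L$ of lists of length $s$. We say that $W$ \emph{resolves} $X$ if $|\Gamma(X;D_1,\ldots,D_L)|\geq K$.

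Suppose that we know the labels of all sets
\begin{equation}\label{eq-leaves}
  X+u_1+\cdots+u_L+c\quad\text{of size }|X|+L+1,\qquad u_i\in D_i,\ c\in[n].
\end{equation}
Then $n^{O(L)}$ calls of \textsc{Step} tell us whether $W$ resolves $X$. If it does, we obtain $K$ labels $\varphi(X+a)$, and from them $\varphi(X)$. The point is that each set in \eqref{eq-leaves} adds $L+1$ coordinates to $X$, of which at most one lies outside $W$.

\begin{lemma}\label{lem-resolve}
  For every $X\subseteq[n]$ and every $V\subseteq[n]\setminus X$ with $|V|\geq M$, at least half of the lists in $V^w$ resolve $X$.
\end{lemma}

\begin{proof}
  Draw $D_1,\ldots,D_L\in V^s$ and $y_0,\ldots,y_L\in V$ independently and uniformly. For $0\leq\ell\leq L$, let $E_\ell$ be the event that $y_0,\ldots,y_\ell$ are distinct and that
  \[
    y_i\in\Gamma\big(X\cup\{y_j\mid j\leq\ell,\ j\neq i\};\,D_{\ell+1},\ldots,D_L\big)\qquad\text{for all }0\leq i\leq\ell.
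  \]
  The event $E_L$ only asks for distinctness, so $\Pr[E_L]\geq1-(L+1)^2/M$.

  Suppose that $E_\ell$ holds and $E_{\ell-1}$ fails. Then the condition in $E_{\ell-1}$ fails for some $i\leq\ell-1$. We bound the probability of this for a fixed $i$. Put
  \[
    a=y_i,\qquad b=y_\ell,\qquad A=X\cup\{y_j\mid j\leq\ell-1,\ j\neq i\}.
  \]
  Condition on the $y_j$ that define $A$ and on $D_{\ell+1},\ldots,D_L$. This fixes the sets $\Gamma_u=\Gamma(A+u;D_{\ell+1},\ldots,D_L)$ for all $u\in V\setminus A$, while $a$, $b$ and $D_\ell$ remain independent and uniform. The event $E_\ell$ gives $a\in\Gamma_b$ and $b\in\Gamma_a$, so $(a,b)$ lies in the set $P$ of Lemma \ref{lem-derive}. The failure at $i$ says that $a$ is not in the output of \textsc{Step} on $A$ and $D_\ell$.

  There are two cases. Either $(a,b)$ is a pair of $P$ that is not derived, which has probability at most $2\eta$ by Lemma \ref{lem-derive}. Or $b$ is one of fewer than $K$ coordinates that form a derived pair with $a$, which has probability at most $K/M$. Summing over $i$ and $\ell$ gives
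  \[
    \Pr[E_0]\geq1-\frac{(L+1)^2}{M}-L^2\Big(2\eta+\frac KM\Big)\geq\frac34.
  \]
  Now $\Pr[E_0]$ is the expected fraction of $V$ that lies in $\Gamma(X;D_1,\ldots,D_L)$. So with probability at least $1/2$ this set has at least $|V|/2\geq K$ elements.
\end{proof}

\subparagraph{One pool of samples.} Whether a list resolves $X$ does not depend on $V$, and Lemma \ref{lem-resolve} holds for \emph{every} large $V$. It follows that the sets from which no resolving list can be formed are confined to a few small containers.

\begin{lemma}\label{lem-container}
  For every $X\subseteq[n]$ there is a family $\cC_X$ of at most $n^h$ subsets of $[n]$, each of size less than $M$, with the following property. If $Z\subseteq[n]\setminus X$ is nonempty and no list in $Z^w$ resolves $X$, then $Z$ is contained in a member of $\cC_X$.
\end{lemma}

\begin{proof}
  Given such a $Z$, start with $V=[n]\setminus X$. As long as $|V|\geq M$, we replace $V$ by a smaller superset of $Z$ as follows.

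  For a list $S$ of at most $w$ elements of $V$, let $p(S)$ be the probability that $S$, extended to length $w$ by independent uniform elements of $V$, resolves $X$. By Lemma \ref{lem-resolve}, the empty list has $p\geq1/2$. Every list in $Z^w$ has $p=0$. Hence there is a list $S$ of fewer than $w$ elements of $Z$ such that $Z$ is contained in
  \[
    V'=\Big\{v\in V\Bigm| p(Sv)\leq p(S)-\frac1{2w}\Big\},
  \]
  where $Sv$ is $S$ followed by $v$. Indeed, otherwise we could append $w$ elements of $Z$ one at a time, losing less than $1/(2w)$ each time, and end with $p>0$.

  Let $\mu=|V'|/|V|$. The difference $p(Sv)-p(S)$ is at most $1$ and has average zero over $v\in V$. So $0\leq-\mu/(2w)+1-\mu$, that is, $\mu\leq1-1/(2w+1)$. We replace $V$ by $V'$.

  The process stops after at most $r=\lceil(2w+1)\ln n\rceil$ rounds, with $Z\subseteq V$ and $|V|<M$. In each round $V'$ is determined by $V$ and $S$, and there are at most $n^w$ choices of $S$. So over all $Z$ there are at most $n^{wr}$ final sets. By \eqref{eq-sizes} we have $wr=O(L^{20}\log^5n)\leq h$.
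\end{proof}

Let $U\subseteq[n]$ be a set of size $m=R+300h$, called the \emph{pool}. For $0\leq i\leq h$ define
\[
  \cX_i=\{X\subseteq[n]\mid |X|=i(L+1)\text{ and }|X\setminus U|\leq i\}.
\]
We call $U$ \emph{good} if every $X\in\cX_0\cup\cdots\cup\cX_{h-1}$ is resolved by some list in $(U\setminus X)^w$.

\begin{lemma}\label{lem-pool}
  A uniformly random pool is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
  Draw the elements $u_1,\ldots,u_m$ of $U$ without replacement. Suppose that $X$ witnesses that $U$ is not good. Put $Y=X\setminus U$ and $I=\{p\in[m]\mid u_p\notin X\}$. Then $|Y|\leq h$ and $|I|\geq300h$. By Lemma \ref{lem-container}, the set $\{u_p\mid p\in I\}$ lies in a member of $\cC_X$.

  We take a union bound over $Y$ and $I$. Fix them, let $j=|I|$, and reveal $u_p$ for all $p\notin I$. This determines $X=Y\cup\{u_p\mid p\notin I\}$ and hence $\cC_X$. The other $j$ elements of $U$ all fall in a given member of $\cC_X$ with probability at most $(M/(n-m))^j\leq(2M/n)^j$. There are at most $(n+1)^h$ choices of $Y$, and at most $(em/j)^j$ choices of $I$ of size $j$. So $U$ fails to be good with probability at most
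  \[
    (n+1)^h\,n^h\sum_{j\geq300h}\Big(\frac{em}{j}\cdot\frac{2M}{n}\Big)^j.
  \]
  Here $m/j=O(L)$, and $M/n=O(L^{-1.5})$ by \eqref{eq-sizes}. The base of the power is therefore $O(n^{-1/64})$, which is at most $n^{-1/100}\leq1/2$ for large $n$. The whole expression is at most $2(n+1)^hn^hn^{-3h}\leq1/2$.
\end{proof}

These lemmas lead to Algorithm \ref{alg-pool}. Every face that it has to solve, in line 4 or through Lemma \ref{lem-hint}, is solved by a recursive call with fresh random choices.

\begin{algorithm}
  \caption{Pool Algorithm}
  \label{alg-pool}
  \KwIn{A USO of the $n$-cube}
  \KwOut{Its sink}
  \lIf{$n<n_0$}{query all vertices and \Return the sink}
  \While{true}
  {
    choose a uniformly random pool $U$\;
    compute $\varphi(X)$ for every $X\in\cX_h$ by solving its face\;
    \For{$i=h-1,\ldots,0$ and every $X\in\cX_i$}
    {
      try all lists in $(U\setminus X)^w$, using the labels of $\cX_{i+1}$\;
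      \leIf{one of them resolves $X$}{compute $\varphi(X)$}{go to line 3}
    }
    \Return $\varphi(\emptyset)$\;
  }
\end{algorithm}

\begin{theorem}\label{thm-cube}
  Algorithm \ref{alg-pool} always returns the sink. On every USO of the $n$-cube, its expected number of vertex queries and its expected running time are $2^{O(n^{31/32}\log n)}$.
\end{theorem}

\begin{proof}
  If $X\in\cX_i$ and the list has its entries in $U\setminus X$, then all sets in \eqref{eq-leaves} belong to $\cX_{i+1}$. So line 6 has the labels that it needs. Every computed label is correct, and hence so is the output. A pass through the while loop succeeds if its pool is good. By Lemma \ref{lem-pool}, the expected number of passes is at most two.

  Consider one pass. A set $X\in\cX_h$ has $R$ elements. It is determined by $X\setminus U$ and $U\setminus X$, which have at most $h$ and $301h$ elements. So line 4 solves at most $(n+1)^{302h}=n^{O(R/L)}$ faces of dimension $n-R$. Lines 5--7 consider at most $(n+1)^R$ sets and at most $n^w$ lists for each, and they call \textsc{Step} $n^{O(L)}$ times per list. So they solve $n^{O(R)}=n^{O(K/L)}$ faces of dimension at most $n-K$. All other work takes time $n^{O(R)}$.

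  Let $T(n)$ be the largest expected running time on a USO of dimension at most $n$, counting a query as one step. Translating a vertex of a face into a vertex of the input cube adds only one polynomial factor overall. For some absolute constant $C$ and all $n\geq n_0$ we have
  \begin{equation}\label{eq-rec}
    T(n)\leq\max\Big\{T(n-1),\ n^{CR/L}\,T(n-R)+n^{CK/L}\,T(n-K)\Big\}.
  \end{equation}

  Put $\psi(n)=n^{31/32}\ln n$. We prove by induction that $T(n)\leq e^{\beta\psi(n)}$ for all $n\geq2$. Here $\beta\geq3(C+1)$ is a constant large enough to cover $n<n_0$. Let $n\geq n_0$ and $r\in\{R,K\}$, so that $L\leq r\leq n/2$. By concavity and $n^{1/32}\leq2L$,
  \[
    \psi(n)-\psi(n-r)\geq\big(n^{31/32}-(n-r)^{31/32}\big)\ln n\geq\frac{31\,r\ln n}{32\,n^{1/32}}\geq\frac{r\ln n}{3L}.
  \]
  Hence $n^{Cr/L}T(n-r)\leq n^{-r/L}e^{\beta\psi(n)}\leq\frac12e^{\beta\psi(n)}$, and \eqref{eq-rec} completes the induction.
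\end{proof}

\subparagraph{From cubes to grids.} Let $G$ be a $d$-dimensional grid USO whose factors have size at most $k$. Ignore the factors of size one, split the others evenly, and run Algorithm \ref{alg-pool} on the induced cube USO of Lemma \ref{lem-induced}. A query to this cube is answered by recursively solving a subgrid with factors of size at most $\lceil k/2\rceil$ and querying its sink. This is the divide-and-conquer scheme of \cite{barba,sun}. It solves $G$ with an expected number of at most $(2T(d))^{\lceil\log_2k\rceil}$ vertex queries. If $k$ is polynomial in $d$, this number is
\begin{equation}\label{eq-small}
  2^{O(d^{31/32}\log^2d)}\leq2^{O(d^{0.97})}.
\end{equation}

Clarkson's reweighting scheme \cite{clarkson,violator} reduces every grid to this case. We include the short argument in order to count vertex queries. Call the $N$ elements of the disjoint union of the factors \emph{directions}, so that a vertex consists of $d$ directions. A direction is a \emph{violator} of a vertex $x$ if the edge from $x$ to its neighbour containing that direction is outgoing. Let $z$ be the global sink. We use two facts.

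\begin{itemize}
  \item[(a)] If $x\neq z$, then some direction of $z$ is a violator of $x$. Otherwise $x$ would be a second sink of the subgrid spanned by $x$ and $z$.
  \item[(b)] Enlarge a fixed subgrid by $r$ directions drawn independently from any distribution, and let $x$ be the sink of the result. Then the violators of $x$ have expected probability mass at most $d/(r+1)$.
\end{itemize}
Fact (b) is the sampling lemma of G\"artner and Welzl \cite{sampling}. To see it, draw $r+1$ directions. One of them can violate the sink for the other $r$ only if it is drawn once and belongs to the sink for all $r+1$. At most $d$ of them do so, and (b) follows by symmetry.

\begin{theorem}\label{thm-vertex}
  There is a Las Vegas algorithm that finds the sink of any $d$-dimensional grid USO with an expected number of $2^{O(d^{0.97})}\log N$ vertex queries, where $N\geq2$ is the sum of the sizes of the factors.
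\end{theorem}

\begin{proof}
  Give every direction weight one. In each round, draw $6d^2$ directions independently with probabilities proportional to the weights. Solve the subgrid spanned by these directions and one fixed vertex, and query its sink $x$. If $x$ has no violator, stop. If its violators carry at most a $1/(3d)$ fraction of the total weight, double their weights.

  By (b) and Markov's inequality, each round stops or doubles with probability at least $1/2$. After $j$ doublings the total weight is at most $Ne^{j/(3d)}$, while by (a) some direction of $z$ has weight at least $2^{j/d}$. Hence $j\leq3d\ln N$, and the expected number of rounds is $O(d\log N)$. The expected cost of a round is bounded by \eqref{eq-small}.
\end{proof}

Recall that a P-matrix is a square matrix whose principal minors are all positive. Given an $n\times n$ P-matrix $\mathbf{M}$ and a vector $\mathbf{q}$, the PLCP asks for $\mathbf{w},\mathbf{z}\geq0$ with $\mathbf{w}=\mathbf{M}\mathbf{z}+\mathbf{q}$ and $\mathbf{w}^{\mathsf T}\mathbf{z}=0$. After a lexicographic perturbation of $\mathbf{q}$, the complementary bases form a USO of the $n$-cube whose sink gives the solution, and a vertex query costs one matrix inversion \cite{stickney}. Likewise, a PGLCP with $d$ blocks and $N$ rows gives a $d$-dimensional grid USO with $N+d$ directions, whose queries take polynomially many arithmetic operations \cite{grids}. The running time of the algorithm of Theorem \ref{thm-vertex} is $2^{O(d^{0.97})}N^{O(1)}$. We obtain the following corollary.

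\begin{corollary}\label{cor-lcp}
  A PLCP of order $n$ can be solved by a Las Vegas algorithm with an expected number of $2^{O(n^{0.97})}$ arithmetic operations. For a PGLCP with $d$ blocks and $N$ rows, $2^{O(d^{0.97})}N^{O(1)}$ operations suffice in expectation.
\end{corollary}

\section{Edge Query Model}

On the $n$-cube a vertex query costs $n$ edge queries, so Theorem \ref{thm-cube} holds unchanged in the edge query model. On a grid, consider one round of the algorithm of Theorem \ref{thm-vertex}. A vertex query inside the sampled subgrid costs $O(d^2)$ edge queries, and finding the violators of $x$ costs at most $N$. So that algorithm uses an expected number of
\begin{equation}\label{eq-edge}
  O(dN\log N)+2^{O(d^{0.97})}\log N
\end{equation}
edge queries. To make the bound linear in $N$, we call it from Clarkson's other sampling scheme \cite{clarkson,violator}, shown as Algorithm \ref{alg-sample}.

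\begin{algorithm}
  \caption{Sampling Algorithm}
  \label{alg-sample}
  \KwIn{A $d$-dimensional grid USO with $N$ directions}
  \KwOut{Its sink}
  let $S$ be the set of directions of an arbitrary vertex\;
  \Repeat{$x$ has no violator}
  {
    draw $\lceil d\sqrt N\rceil$ directions independently and uniformly\;
    using Theorem \ref{thm-vertex}, find the sink $x$ of the subgrid spanned by them and $S$\;
    find the violators of $x$, and add them to $S$ if there are at most $2\sqrt N$\;
  }
  \Return $x$\;
\end{algorithm}

\begin{theorem}\label{thm-edge}
  Algorithm \ref{alg-sample} finds the sink of any $d$-dimensional grid USO with an expected number of $O(dN)+2^{O(d^{0.97})}$ edge queries.
\end{theorem}

\begin{proof}
  By (b), the vertex $x$ has at most $\sqrt N$ violators in expectation. So each round stops or enlarges $S$ with probability at least $1/2$. No violator of $x$ lies in $S$, so by (a) each enlargement adds a new direction of the global sink. Hence there are at most $d$ enlargements, the expected number of rounds is $O(d)$, and every subgrid in line 4 has $O(d\sqrt N)$ directions. By \eqref{eq-edge}, the expected number of edge queries is at most
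  \[
    O(dN+d^3\sqrt N\log N)+2^{O(d^{0.97})}\log N.
  \]
  The theorem follows, since $d^3\sqrt N\log N=O(N+d^{12})$ and the last term is at most $2^{O(d^{0.97})}+\log^2N$.
\end{proof}

\section{Conclusion}
We have shown that acyclicity is not needed to find the sink of a USO in subexponential time. The property that replaces it is statistical: the sinks of nearby faces predict one another on many coordinates (Lemma \ref{lem-rule}).

Several questions remain. Our exponent is far from the $\sqrt n$ of \textsc{Random-Facet} on acyclic orientations. Most of the loss comes from the length of the lists in Lemma \ref{lem-resolve}, which is then squared in Lemma \ref{lem-container}. Can general USOs be solved with $2^{n^{1/2+o(1)}}$ queries? Our algorithm also stores subexponentially many labels, and we do not know how to run it in polynomial space. Finally, its only random choice is the pool, and it is open whether a deterministic algorithm can find the sink with $2^{o(n)}$ queries.

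\end{document}
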